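\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem*{lem}{Lemma}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Return probability of non-symmetric random walks]{On the return probability of non-symmetric random walks on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an irreducible aperiodic probability measure on a finitely generated group, with finite second moment and no drift in the abelianization. Without any symmetry assumption, we prove that the logarithm of its return probability is comparable to that of the simple random walk. On an amenable group this determines, up to constants in the exponent, the subexponential factor in the return probability of every finitely supported irreducible aperiodic walk. The proof uses an extremal function of a logarithmic Sobolev inequality as a conformal factor on the Cayley graph.
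\end{abstract}

\maketitle

Let $G$ be an infinite group with a finite symmetric generating set $S\not\ni\id$ and word length $|\cdot|$. The return probability of $G$ is
$$\phi(n)=\sigma^{*n}(\id),\qquad \sigma=\frac12\delta_{\id}+\frac1{2|S|}\sum_{s\in S}\delta_s .$$
We call a probability measure $\mu$ on $G$ \emph{admissible} if it is irreducible and aperiodic, that is, if for each $g\in G$ we have $\mu^{*n}(g)>0$ for all large $n$. We call it \emph{centered} if $\sum_g\mu(g)|g|^2<\infty$ and $\sum_g\mu(g)\chi(g)=0$ for every homomorphism $\chi:G\to\mathbb R$. The question studied here is whether $\phi$ governs the return probability of every admissible centered measure.

For symmetric measures the answer is known. Write $\psi\simeq\phi$ if, for some integer $K$ and all large $n$, $K^{-1}\phi(Kn)\le\psi(n)\le K\phi(\lfloor n/K\rfloor)$. Pittet and Saloff-Coste \cite{PSC00} proved that $\mu^{*2n}(\id)\simeq\phi(n)$ for symmetric admissible $\mu$ with finite second moment, and that the class of $\phi$ is a quasi-isometry invariant. By Kesten's theorem \cite{KES}, $\phi$ decays subexponentially exactly when $G$ is amenable.

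Upper bounds do not need symmetry: see \cite{VSC}, and the Gaussian estimates of Mathieu \cite{MAT} and Dungey \cite{DUN} for centered walks. The usual lower bounds do need it, since they start from $\mu^{*2n}(\id)=\|\mu^{*n}\|_2^2$. For finitely supported non-symmetric measures there are two general results. On groups of polynomial growth, Alexopoulos \cite{ALE02} proved a local limit theorem for centered walks. On arbitrary amenable groups, Dougall and Sharp \cite{DS21,DS24} found the exponential rate
\begin{equation}\label{rho}
\limsup_{n\to\infty}\mu^{*n}(\id)^{1/n}=\rho(\mu):=\min_{\chi\in\mathrm{Hom}(G,\mathbb R)}\sum_g\mu(g)e^{\chi(g)} ,
\end{equation}
which is $1$ for centered walks. To our knowledge, no lower bound on the subexponential factor was available for general amenable groups. We determine this factor on the logarithmic scale.

\begin{theo}\label{main}
Let $\mu$ be an admissible centered probability measure on an infinite finitely generated group $G$. There are constants $c,C>0$ such that, for all large $n$,
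$$\phi(n)^C\le\mu^{*n}(\id)\le\phi(n)^c .$$
\end{theo}

The lower bound is the new part. The theorem gives $\mu^{*n}(\id)\simeq\phi(n)$ whenever $\phi^2\simeq\phi$. This holds for polycyclic groups of exponential growth, where $\phi(n)\simeq\exp(-n^{1/3})$, and for the lamplighter groups $\mathbb Z_2\wr\mathbb Z^d$, where $\phi(n)\simeq\exp(-n^{d/(d+2)})$, see \cite{ALE92,PSC02}. It also holds for any group commensurable with its square, such as the first Grigorchuk group. In polynomial growth, the result of \cite{ALE02} is more precise than ours. For the remaining groups we obtain the logarithmic comparison only, and we do not know whether it can be improved to $\simeq$.

An exponential change of measure removes the centering assumption.

\begin{theo}\label{drift}
Let $\mu$ be a finitely supported admissible probability measure on an infinite finitely generated amenable group $G$, and let $\chi$ realize the minimum $\rho=\rho(\mu)$ in \eqref{rho}. There are $c,C>0$ such that, for all large $n$,
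$$\rho^n\phi(n)^C\le\mu^{*n}(\id)\le\rho^n\phi(n)^c .$$
Moreover, for each fixed $x\in G$,
$$\frac{\mu^{*n}(x)}{\mu^{*n}(\id)}=e^{-\chi(x)}+O\left(\sqrt{\frac{|\log\phi(n)|}{n}}\right).$$
\end{theo}

The first statement refines \eqref{rho}, and the second gives a rate in the ratio limit theorem of \cite{DS24}.

\medskip Our starting point comes from Petrides \cite{PET}. Following Ledoux \cite{LED} and Druet \cite{DRU}, he uses an extremal function of a sharp Sobolev inequality as a conformal factor, and minimality gives the new metric a large first eigenvalue. We do this on the Cayley graph, with a discrete form of the logarithmic functional of Rothaus \cite{ROT} and Perelman \cite{PER}. The reweighted graph has a spectral gap, and even a logarithmic Sobolev inequality, at any prescribed time scale. The weight can therefore replace the Gaussian in Nash's lower bound for heat kernels \cite{NAS}, with no information on the geometry of $G$. We exploit it by Gross's differentiation \cite{GRO} with a decreasing exponent, that is, by reverse hypercontractivity \cite{BOR,MOS}. Centering is used in a single lemma, a nonlinear counterpart of the sector estimates in \cite{MAT,DUN}.

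\medskip For $u\in\ell^2(G)$, set
$$\Delta u(x)=\sum_{s\in S}\big(u(x)-u(xs)\big),\qquad E(u)=\frac12\sum_{x\in G}\sum_{s\in S}\big(u(xs)-u(x)\big)^2=\langle u,\Delta u\rangle .$$
For $\tau>0$ and finitely supported $u$ with $\|u\|_2=1$, let
$$J_\tau(u)=\tau E(u)+H(u),\qquad H(u)=-\sum_x u(x)^2\log u(x)^2\ge0 ,$$
and let $W(\tau)$ be the infimum of $J_\tau$ over these functions. Clearly
\begin{equation}\label{doubling}
W(\tau)\le W(K\tau)\le KW(\tau)\qquad\text{for }K\ge1 .
\end{equation}
We will show that every admissible centered $\mu$ satisfies, for large $n$,
\begin{equation}\label{goal}
e^{-CW(n)}\le\mu^{*n}(\id)\le e^{-cW(n)} .
\end{equation}
Applying this to $\mu$ and to $\sigma$ gives Theorem \ref{main}. The constants $c,C$ depend only on $G,S,\mu$ and may change from line to line.

We first note that
\begin{equation}\label{logbound}
W(\tau)\ge\tfrac14\log\tau\qquad\text{for large }\tau .
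\end{equation}
Indeed, let $M=\max|u|$, so that $M^2\ge e^{-H(u)}$. Along an infinite self-avoiding path issued from a maximum point, $|u|$ drops to $M/2$ or less within $4/M^2$ steps. The Cauchy--Schwarz inequality gives $E(u)\ge M^4/16\ge e^{-2H(u)}/16$. Thus either $H(u)\ge\frac14\log\tau$ or $\tau E(u)\ge\sqrt\tau/16$.

Until \eqref{lower} and \eqref{upper} are proved, we assume that
\begin{equation}\label{alpha}
\mu\ge\alpha\quad\text{on }S\cup\{\id\},\qquad\text{for some }0<\alpha\le\tfrac12 .
\end{equation}

\medskip We now construct the conformal factor. Fix $\tau>0$. Choose a finite set $\Omega$ such that the minimum $w$ of $J_\tau$ among unit vectors supported in $\Omega$ satisfies $w\le W(\tau)+1$. Since $E(|u|)\le E(u)$, there is a minimizer $u\ge0$, and after shrinking $\Omega$ we may assume that $u>0$ on $\Omega$. The Euler--Lagrange equation is
\begin{equation}\label{EL}
\tau\Delta u=(w+\log u^2)\,u\qquad\text{on }\Omega ,
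\end{equation}
where the multiplier is identified by summing against $u$. If $o$ is a maximum point of $u$, then
\begin{equation}\label{peak}
u(o)^2\ge e^{-H(u)}\ge e^{-w} .
\end{equation}

Give each vertex $x$ the mass $u(x)^2$ and each edge $\{x,xs\}$ the conductance $u(x)u(xs)$. The Dirichlet form of this weighted graph is
$$E_u(v)=\frac12\sum_{x,s}u(x)u(xs)\big(v(xs)-v(x)\big)^2 .$$
Expanding the squares gives $E(uv)=E_u(v)+\sum_x v^2u\Delta u$, which replaces the conformal transformation law of the Laplacian. Suppose that $\sum_x u^2v^2=1$. By \eqref{EL},
$$\tau E(uv)=\tau E_u(v)+w+\sum_{x\in\Omega}u^2v^2\log u^2 .$$
We draw two consequences. The minimality $J_\tau(uv)\ge w$ becomes
\begin{equation}\label{LSI}
\sum_x u^2v^2\log v^2\le\tau E_u(v) ,
\end{equation}
and $u\le1$ gives
\begin{equation}\label{energy}
E(uv)\le E_u(v)+\frac w\tau .
\end{equation}
At second order near $v=1$, \eqref{LSI} says that the weighted graph has spectral gap at least $2/\tau$. This is the analogue of the eigenvalue bound in \cite{PET}. We will use the full inequality.

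\medskip Let $Lf(x)=\sum_g\mu(g)\big(f(xg)-f(x)\big)$. This operator is not self-adjoint, and the measure $u^2$ is not invariant under it. The next lemma deals with both defects.

\begin{lem}
There is a constant $C_1>0$, depending only on $G,S,\mu,\alpha$, such that for every bounded $f:G\to(0,\infty)$ and every finitely supported $a:G\to[0,\infty)$,
$$\sum_x a(x)^2\,\frac{Lf(x)}{f(x)}\ge\alpha D(a,f)-C_1E(a) ,$$
where
$$D(a,f)=\sum_{x,s}a(x)a(xs)\sinh^2\left(\frac14\log\frac{f(xs)}{f(x)}\right).$$
\end{lem}

\medskip {\bf Proof.}
Write $E=E(a)$, $D=D(a,f)$, $\varphi=\log f$ and
$$A(g)=\sum_x a(x)^2\big(e^{\varphi(xg)-\varphi(x)}-1\big).$$
We have to bound $\sum_g\mu(g)A(g)$ from below. We split $\mu=\alpha\mathbf 1_S+\mu_1$, with $\mu_1\ge0$, and start with the symmetric part.

For an edge from $x$ to $xs$, put $a_0=a(x)$, $a_1=a(xs)$ and $z=\varphi(xs)-\varphi(x)$. Its two orientations contribute to $\sum_sA(s)$ the amount
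$$a_0^2(e^z-1)+a_1^2(e^{-z}-1)=\big(a_0e^{z/2}-a_1e^{-z/2}\big)^2-(a_0-a_1)^2 .$$
If $a_0a_1>0$ and $r=\log(a_1/a_0)$, the two squares on the right are $4a_0a_1\sinh^2\frac{z-r}2$ and $4a_0a_1\sinh^2\frac r2$. Since $\frac{|z|}4\le\max\big(\frac{|z-r|}2,\frac{|r|}2\big)$, the contribution is at least
$$4a_0a_1\sinh^2\frac z4-2(a_0-a_1)^2 .$$
This bound is obvious when $a_0a_1=0$. Summing over the edges,
\begin{equation}\label{sym}
\sum_{s\in S}A(s)\ge2D-2E .
\end{equation}

For the other part, define
$$\Lambda(s)=\sum_x\min\big(a(x),a(xs)\big)^2\big(\varphi(xs)-\varphi(x)\big),$$
so that $\Lambda(s^{-1})=-\Lambda(s)$. For a word $\omega=s_1\cdots s_k$ in $S$, put $\Lambda(\omega)=\sum_i\Lambda(s_i)$ and $|\omega|=k$. We claim that if $\omega$ represents $g$, then
\begin{equation}\label{word}
A(g)\ge\Lambda(\omega)-|\omega|^2R,\qquad\text{where }R=16\sqrt{2ED}+2E .
\end{equation}
Let $g_0=\id$ and $g_i=s_1\cdots s_i$, and consider the functions
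$$z_i(x)=\varphi(xg_i)-\varphi(xg_{i-1}),\qquad m_i(x)=\min\big(a(xg_{i-1}),a(xg_i)\big),$$
$$b(x)=\min_{0\le i\le k}a(xg_i),\qquad d(x)=\sum_{i=1}^k\big|a(xg_i)-a(xg_{i-1})\big| .$$
Both $a$ and the $m_i$ lie between $b$ and $b+d$. By translation invariance of the counting measure and $y^2\le16\sinh^2(y/4)$,
\begin{equation}\label{norms}
\sum_x m_i^2z_i=\Lambda(s_i),\qquad\|m_iz_i\|_2\le4\sqrt D,\qquad\|d\|_2\le k\sqrt{2E} .
\end{equation}
Put $z=\sum_iz_i$ and write $a^2=b^2+2b(a-b)+(a-b)^2$. We use $e^z-1\ge z$ against the first two terms and $e^z-1\ge-1$ against the third. This gives, pointwise,
$$a^2(e^z-1)\ge b^2z-2d\,b|z|-d^2\ge\sum_im_i^2z_i-4d\sum_im_i|z_i|-d^2 ,$$
where the last step uses $b\le m_i$ and $m_i^2-b^2\le2dm_i$. Summing over $x$, the Cauchy--Schwarz inequality and \eqref{norms} give \eqref{word}.

If $\omega$ represents $\id$, we apply \eqref{word} to $\omega$ and to the inverse word. As $A(\id)=0$, we get
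\begin{equation}\label{relator}
|\Lambda(\omega)|\le|\omega|^2R .
\end{equation}

Let $[\omega]\in\mathbb R^S$ count the letters of $\omega$, and let $V\subset\mathbb R^S$ be spanned by the vectors $[\omega]$ of the words representing $\id$. A linear form on $\mathbb R^S$ that vanishes on $V$ defines a homomorphism $G\to\mathbb R$. Choose a geodesic word $\omega_g$ for each $g$. Every homomorphism $G\to\mathbb R$ has zero integral against $\mu$ and against $\mathbf 1_S$, hence against $\mu_1$. So $\sum_g\mu_1(g)[\omega_g]$ belongs to $V$, and we can write it as a finite sum $\sum_jc_j[\eta_j]$, where $c_j\in\mathbb R$ and the words $\eta_j$ represent $\id$. These data do not depend on $a$ or $f$. By \eqref{word} and \eqref{relator},
$$\sum_g\mu_1(g)A(g)\ge-BR,\qquad B=\sum_g\mu_1(g)|g|^2+\sum_j|c_j||\eta_j|^2<\infty .$$
We add $\alpha$ times \eqref{sym} and use $16B\sqrt{2ED}\le\alpha D+128B^2E/\alpha$. The lemma follows with $C_1=2\alpha+2B+128B^2/\alpha$.
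\hfill $\diamondsuit$

\medskip We can now prove the lower bound in continuous time, for the measures
$$h_t=e^{-t}\sum_{k\ge0}\frac{t^k}{k!}\,\mu^{*k} .$$
Let $\varepsilon>0$ and $f_t=e^{tL}(\delta_o+\varepsilon)$. This function is bounded and positive, and $f_t(o)=h_t(\id)+\varepsilon$. Set
$$Z(t,p)=\sum_{x\in\Omega}u(x)^2f_t(x)^p,\qquad N(t,p)=\frac1p\log Z(t,p) .$$
Since $Z(t,0)=1$, the function $N$ extends smoothly across $p=0$.

For $0<|p|\le1$, put $v=f_t^{p/2}/\sqrt Z$, $a=uv$ and $D=D(a,f_t)$. Then $\sum_xu^2v^2=1$ and
$$\partial_tN=\sum_xa^2\,\frac{Lf_t}{f_t},\qquad\partial_pN=\frac1{p^2}\sum_xu^2v^2\log v^2 .$$
Using $|\sinh(py)|\le|p||\sinh y|$, we also have
$$E_u(v)=2\sum_{x,s}a(x)a(xs)\sinh^2\left(\frac p4\log\frac{f_t(xs)}{f_t(x)}\right)\le2p^2D .$$
Fix $p_0\in(0,1]$ with $4C_1p_0^2\le\alpha$. For $0<|p|\le p_0$, inequality \eqref{LSI} gives
$$\partial_pN\le2\tau D ,$$
while the lemma and \eqref{energy} give
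$$\partial_tN\ge\alpha D-C_1\left(2p^2D+\frac w\tau\right)\ge\frac\alpha2D-\frac{C_1w}\tau .$$
We choose $p(t)=p_0-\frac{\alpha t}{4\tau}$, which reaches $-p_0$ at time $T=8p_0\tau/\alpha$. The terms in $D$ cancel, and
$$\frac d{dt}N(t,p(t))\ge-\frac{C_1w}\tau\qquad\text{on }[0,T] .$$
Keeping only the term $x=o$ in $Z$ and using \eqref{peak}, we have
$$N(0,p_0)\ge-\frac w{p_0},\qquad N(T,-p_0)\le\log f_T(o)+\frac w{p_0} .$$
Therefore
$$\log\big(h_T(\id)+\varepsilon\big)\ge-\left(\frac2{p_0}+\frac{8p_0C_1}\alpha\right)w .$$
Let $\varepsilon\to0$. Since $\tau$ is arbitrary and $w\le W(\tau)+1$, \eqref{doubling} provides a constant $C_2$ such that
\begin{equation}\label{continuous}
h_t(\id)\ge e^{-C_2(W(t)+1)}\qquad\text{for all }t>0 .
\end{equation}

\medskip To return to discrete time, put $\beta=1-\alpha$ and write $\mu=\alpha\delta_{\id}+\beta\mu'$, where $\mu'$ is a probability measure. With $b_k=(\mu')^{*k}(\id)\le1$,
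$$h_n(\id)=\sum_{k\ge0}e^{-\beta n}\frac{(\beta n)^k}{k!}\,b_k,\qquad\mu^{*n}(\id)=\sum_{k=0}^n\binom nk\beta^k\alpha^{n-k}\,b_k .$$
Let $Q=C_2(W(n)+1)$ and $y=\sqrt{4\beta n(Q+2)}$. If $y>\alpha n$, then $Q+2>\alpha^2n/4$, and so $\mu^{*n}(\id)\ge\alpha^n\ge e^{-C(Q+2)}$.

Suppose now that $y\le\alpha n$, so that also $y\le\beta n$. By the Chernoff bound, a Poisson variable of mean $\beta n$ deviates from its mean by more than $y$ with probability at most
$$2e^{-y^2/(4\beta n)}=2e^{-Q-2}\le\tfrac12e^{-Q} .$$
By \eqref{continuous}, there is an integer $k$ with $|k-\beta n|\le y$ and $b_k\ge\frac12e^{-Q}$. In particular $0\le k\le n$. We use the standard lower bound for binomial probabilities \cite[Theorem 11.1.4]{CT} and bound the relative entropy by the $\chi^2$ divergence:
$$\binom nk\beta^k\alpha^{n-k}\ge\frac1{n+1}\exp\left(-\frac{(k-\beta n)^2}{\alpha\beta n}\right)\ge\frac{e^{-4(Q+2)/\alpha}}{n+1} .$$
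The factor $n+1$ and the additive constants are absorbed by \eqref{logbound}. In both cases, for large $n$,
\begin{equation}\label{lower}
\mu^{*n}(\id)\ge e^{-CW(n)} .
\end{equation}

\medskip The upper bound is the classical argument with Nash inequalities \cite{VSC,COU}, which we include in order to have it in terms of $W$. Let $P=I+L$. By \eqref{alpha},
$$\|F\|_2^2-\|PF\|_2^2=\frac12\sum_{x,g,g'}\mu(g)\mu(g')\big(F(xg)-F(xg')\big)^2\ge2\alpha^2E(F) .$$
If $F$ is finitely supported and $\|F\|_2=1$, Jensen's inequality gives $H(F)\le2\log\|F\|_1$, and hence
$$nE(F)\ge W(n)-2\log\|F\|_1 .$$
By truncation, this holds for all $F\in\ell^1(G)$ with $\|F\|_2=1$. We apply it to $P^k\delta_{\id}$, normalized in $\ell^2$. The numbers $\ell_k=-\log\|\mu^{*k}\|_2^2$ are nondecreasing, with $\ell_0=0$, and for $k<n$ we obtain
$$\ell_{k+1}-\ell_k\ge1-\frac{\|P^{k+1}\delta_{\id}\|_2^2}{\|P^k\delta_{\id}\|_2^2}\ge\frac{2\alpha^2}n\big(W(n)-\ell_n\big).$$
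Summing over $k$ gives $\ell_n\ge\alpha^2W(n)$, that is,
\begin{equation}\label{upper}
\|\mu^{*n}\|_2\le e^{-\alpha^2W(n)/2} .
\end{equation}

\medskip We finally remove assumption \eqref{alpha}. If $\mu$ is admissible and centered, choose $m$ such that $\mu^{*j}>0$ on $S\cup\{\id\}$ for all $j\ge m$. The measure $\nu=\mu^{*m}$ is centered and satisfies \eqref{alpha}. Writing $n=qm+j$ with $m\le j<2m$, we have
$$\mu^{*j}(\id)\,\nu^{*q}(\id)\le\mu^{*n}(\id)\le\|\nu^{*q}\|_2 .$$
Now \eqref{lower} and \eqref{upper} for $\nu$, together with \eqref{doubling} and \eqref{logbound}, give \eqref{goal}. This proves Theorem \ref{main}.

\medskip We turn to Theorem \ref{drift}, using the same change of measure as \cite{DS21,DS24}. Since the support of $\mu$ generates $G$ as a semigroup, every nonzero homomorphism $G\to\mathbb R$ is positive somewhere on it. The function minimized in \eqref{rho} is thus proper on the finite-dimensional space $\mathrm{Hom}(G,\mathbb R)$, and a minimizer $\chi$ exists. The first-order condition says that the admissible probability measure $\tilde\mu=\rho^{-1}e^\chi\mu$ is centered. Since
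\begin{equation}\label{tilt}
\mu^{*n}(x)=\rho^ne^{-\chi(x)}\tilde\mu^{*n}(x) ,
\end{equation}
the first statement is Theorem \ref{main} for $\tilde\mu$.

The second follows from a quantitative form of the usual passage from return probabilities to ratio limits (compare \cite{AVE,DS24}). Put $\varepsilon_n=\sqrt{|\log\phi(n)|/n}$, which tends to $0$ because $G$ is amenable. Fix $k$ with $\tilde\mu^{*k}(x^{-1})>0$ and $\tilde\mu^{*k}(\id)>0$. Let $(\xi_1,\dots,\xi_{n+k})$ have the product law $\tilde\mu^{\otimes(n+k)}$ conditioned on $\xi_1\cdots\xi_{n+k}=\id$. By \eqref{goal} and \eqref{doubling}, its relative entropy with respect to the product law is
$$-\log\tilde\mu^{*(n+k)}(\id)\le Cn\varepsilon_n^2 .$$
The conditioned law is invariant under cyclic shifts, and relative entropy with respect to a product measure is superadditive over disjoint blocks. Hence the law of $\xi_1\cdots\xi_k$ has relative entropy $O(\varepsilon_n^2)$ with respect to $\tilde\mu^{*k}$. This law gives to $g$ the mass $\tilde\mu^{*k}(g)\,\tilde\mu^{*n}(g^{-1})/\tilde\mu^{*(n+k)}(\id)$. Pinsker's inequality at $g=x^{-1}$ and $g=\id$ then yields
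$$\frac{\tilde\mu^{*n}(x)}{\tilde\mu^{*(n+k)}(\id)}=1+O(\varepsilon_n),\qquad\frac{\tilde\mu^{*n}(\id)}{\tilde\mu^{*(n+k)}(\id)}=1+O(\varepsilon_n) .$$
Dividing and using \eqref{tilt} proves Theorem \ref{drift}.

\begin{thebibliography}{99}

\bibitem{ALE92}
G.~Alexopoulos.
\newblock A lower estimate for central probabilities on polycyclic groups.
\newblock {\em Canad. J. Math.}, 44:897--910, 1992.

\bibitem{ALE02}
G.~Alexopoulos.
\newblock Random walks on discrete groups of polynomial volume growth.
\newblock {\em Ann. Probab.}, 30:723--801, 2002.

\bibitem{AVE}
A.~Avez.
\newblock Limite de quotients pour des marches al\'eatoires sur des groupes.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A}, 276:317--320, 1973.

\bibitem{BOR}
C.~Borell.
\newblock Positivity improving operators and hypercontractivity.
\newblock {\em Math. Z.}, 180:225--234, 1982.

\bibitem{COU}
T.~Coulhon.
\newblock Ultracontractivity and {N}ash type inequalities.
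\newblock {\em J. Funct. Anal.}, 141:510--539, 1996.

\bibitem{CT}
T.~M. Cover and J.~A. Thomas.
\newblock {\em Elements of information theory}.
\newblock Wiley, second edition, 2006.

\bibitem{DS21}
R.~Dougall and R.~Sharp.
\newblock Anosov flows, growth rates on covers and group extensions of subshifts.
\newblock {\em Invent. Math.}, 223:445--483, 2021.

\bibitem{DS24}
R.~Dougall and R.~Sharp.
\newblock A non-symmetric {K}esten criterion and ratio limit theorem for random walks on amenable groups.
\newblock {\em Int. Math. Res. Not.}, 2024.

\bibitem{DRU}
O.~Druet.
\newblock Optimal {S}obolev inequalities and extremal functions. {T}he three-dimensional case.
\newblock {\em Indiana Univ. Math. J.}, 51:69--88, 2002.

\bibitem{DUN}
N.~Dungey.
\newblock Properties of random walks on discrete groups: time regularity and off-diagonal estimates.
\newblock {\em Bull. Sci. Math.}, 132:359--381, 2008.

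\bibitem{GRO}
L.~Gross.
\newblock Logarithmic {S}obolev inequalities.
\newblock {\em Amer. J. Math.}, 97:1061--1083, 1975.

\bibitem{KES}
H.~Kesten.
\newblock Full {B}anach mean values on countable groups.
\newblock {\em Math. Scand.}, 7:146--156, 1959.

\bibitem{LED}
M.~Ledoux.
\newblock The geometry of {M}arkov diffusion generators.
\newblock {\em Ann. Fac. Sci. Toulouse Math. (6)}, 9:305--366, 2000.

\bibitem{MAT}
P.~Mathieu.
\newblock Carne--{V}aropoulos bounds for centered random walks.
\newblock {\em Ann. Probab.}, 34:987--1011, 2006.

\bibitem{MOS}
E.~Mossel, K.~Oleszkiewicz, and A.~Sen.
\newblock On reverse hypercontractivity.
\newblock {\em Geom. Funct. Anal.}, 23:1062--1097, 2013.

\bibitem{NAS}
J.~Nash.
\newblock Continuity of solutions of parabolic and elliptic equations.
\newblock {\em Amer. J. Math.}, 80:931--954, 1958.

\bibitem{PER}
G.~Perelman.
\newblock The entropy formula for the {R}icci flow and its geometric applications.
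\newblock arXiv:math/0211159, 2002.

\bibitem{PET}
R.~Petrides.
\newblock On a rigidity result for the first conformal eigenvalue of the {L}aplacian.
\newblock arXiv:1310.4698, 2013.

\bibitem{PSC00}
C.~Pittet and L.~Saloff-Coste.
\newblock On the stability of the behavior of random walks on groups.
\newblock {\em J. Geom. Anal.}, 10:713--737, 2000.

\bibitem{PSC02}
C.~Pittet and L.~Saloff-Coste.
\newblock On random walks on wreath products.
\newblock {\em Ann. Probab.}, 30:948--977, 2002.

\bibitem{ROT}
O.~S. Rothaus.
\newblock Logarithmic {S}obolev inequalities and the spectrum of {S}chr\"odinger operators.
\newblock {\em J. Funct. Anal.}, 42:110--120, 1981.

\bibitem{VSC}
N.~Th. Varopoulos, L.~Saloff-Coste, and T.~Coulhon.
\newblock {\em Analysis and geometry on groups}.
\newblock Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
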